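\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tQ}{\widetilde{Q}}

\title[Multiplicity of the first eigenvalue]{Sublinear multiplicity of the first eigenvalue of the Laplacian on a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that the first non-zero eigenvalue of the Laplacian on a closed surface of genus $\gamma$ has multiplicity $O(\gamma/\log\gamma)$, uniformly over all Riemannian metrics. The same bound holds for Schr\"odinger operators. The proof applies concentration estimates to a measure built from the eigenspace. The method also shows that the second eigenvalue of a connected graph of bounded degree on $n$ vertices has multiplicity $O(n/\log^{2}n)$.
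\end{abstract}

\maketitle

\section{Introduction}

On a closed surface the topology restricts the multiplicities of the eigenvalues of the Laplacian. This was discovered by Cheng \cite{Ch}, and it has no counterpart in higher dimensions (\cite{C1}). This paper concerns the growth of the largest multiplicity of the first eigenvalue with the genus.

Let $(M,g)$ be a closed connected Riemannian surface, orientable or not, and let $V$ be a smooth real function on $M$. We list the eigenvalues of $-\Delta+V$ as $\lambda_{0}<\lambda_{1}\leq\lambda_{2}\leq\cdots$, and write $m(M,g,V)$ for the multiplicity of $\lambda_{1}$. In terms of the genus $\gamma$, Cheng's bound is quadratic, and its improvements by Besson \cite{B}, Nadirashvili \cite{N} and S\'evennec \cite{Se} are linear. Colin de Verdi\`ere \cite{C2} constructed examples of order $\sqrt{\gamma}$ and conjectured a formula of this order for the maximum. It has been a long-standing problem whether the maximum is even $o(\gamma)$. Letrouit and Machado \cite{LM} obtained such a bound for negatively curved surfaces with controlled geometry. Our first result solves the problem for all metrics and potentials. We denote by $\chi(M)$ the Euler characteristic.

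\begin{thm}\label{thm:surface}
There is a universal constant $C>0$ such that for every closed connected Riemannian surface $(M,g)$ and every smooth potential $V$,
\begin{equation*}
m(M,g,V)\leq C\,\frac{4-\chi(M)}{\log\bigl(4-\chi(M)\bigr)}.
\end{equation*}
\end{thm}

We do not reach the order $\sqrt{\gamma}$. A comparison with the earlier bounds is given in Remark \ref{rem:comparison}.

Our method has points in common with the work of Funano and Sakurai \cite{FS} on concentration of eigenfunctions. They combined the fact that a nodal domain has the same first Dirichlet eigenvalue as the eigenfunction with the layer test functions of Gromov and Milman \cite{GM}, and obtained control of eigenfunctions on subsets of large measure. We use a vector-valued analogue of this fact about nodal domains. The length of a tuple of $\lambda_{1}$-eigenfunctions has Rayleigh quotient at most $\lambda_{1}$, and the defect measures how fast the direction of the tuple turns. Layer test functions show that the defect is small where the tuple is large. We then prove that, on a subset of large measure, the eigenspace is described by $O(\gamma)$ short tuples.

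The analogous problem for graphs was raised by Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ}. They proved that the second largest adjacency eigenvalue of a connected graph of bounded degree on $n$ vertices has multiplicity $O(n/\log\log n)$. For regular graphs McKenzie, Rasmussen and Srivastava \cite{MRS} improved this to $n/(\log n)^{1/5-o(1)}$. A \textit{Schr\"odinger operator} on a finite simple graph is a real symmetric matrix $H$ such that, for distinct vertices $x,y$, we have $H_{xy}<0$ if they are adjacent and $H_{xy}=0$ otherwise.

\begin{thm}\label{thm:graph}
Let $G$ be a finite connected graph with $e\geq2$ edges and maximum degree $d$. Then the second smallest eigenvalue of every Schr\"odinger operator on $G$ has multiplicity at most
\begin{equation}\label{eq:graph}
d+C\,\frac{e}{\log^{2}e},
\end{equation}
where $C>0$ is a universal constant. In particular, if $G$ has $n$ vertices, then its second largest adjacency eigenvalue has multiplicity $O(dn/\log^{2}n)$.
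\end{thm}

\begin{rem}
Stars show that the term $d$ in (\ref{eq:graph}) is needed. The other term cannot be replaced by $Ce^{1-c}$ with $c>0$. Indeed, for a prime power $q>k$, the Wenger graph $W_{k}(q)$ is connected and $q$-regular with $q^{k+2}$ edges, and its second eigenvalue $\sqrt{kq}$ has multiplicity $(q-1)\binom{q}{k}$ (\cite{CLL}).
\end{rem}

Let $N_{\alpha}(k)$ be the largest number of lines through the origin of $\mathbb{R}^{k}$ with pairwise angle $\arccos\alpha$. Theorem \ref{thm:graph} improves the error term $O(k/\log\log k)$ of \cite{JTYZZ} as follows.

\begin{cor}\label{cor:lines}
Let $\alpha\in(0,1)$, and assume that $(1-\alpha)/(2\alpha)$ is not the largest adjacency eigenvalue of a finite graph. Then there is a constant $C_{\alpha}>0$ such that for all $k\geq2$,
\begin{equation*}
N_{\alpha}(k)\leq k+C_{\alpha}\,\frac{k}{\log^{2}k}.
\end{equation*}
\end{cor}

\section{Energy measures}\label{sec:energy}

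In this section $(M,g)$ is a closed connected Riemannian manifold of any dimension, with volume measure $v_{g}$. Let $E$ be the $\lambda_{1}$-eigenspace of $-\Delta+V$, and put $m:=\dim E$. Since $\lambda_{0}$ is simple, the quadratic form
\begin{equation*}
q(f):=\int_{M}\bigl(|\nabla f|^{2}+(V-\lambda_{1})f^{2}\bigr)\,dv_{g}
\end{equation*}
is not negative definite on any two-dimensional subspace. The letter $C$ stands for universal constants, which may change from line to line.

\subsection{Isotropic bases}
For a locally Lipschitz map $F$ into a Euclidean space, we set $a(F):=|F|^{2}\,|\nabla(F/|F|)|^{2}$ where $F\neq0$, and $a(F):=0$ elsewhere. Almost everywhere we have
\begin{equation}\label{eq:angular}
a(F)=|\nabla F|^{2}-\bigl|\nabla|F|\bigr|^{2}.
\end{equation}
Let $\Phi=(f_{1},\dots,f_{k})$ consist of $k\geq2$ linearly independent elements of $E$. We put $\rho:=|\Phi|$ and $M':=\{\rho>0\}$, and on $M'$ we define
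\begin{equation*}
u:=\Phi/\rho,\qquad dw:=\rho^{2}\,dv_{g},\qquad d\mu:=|\nabla u|^{2}\,dw=a(\Phi)\,dv_{g}.
\end{equation*}
Both measures are extended by zero to $M$. We call $\mu$ the \textit{energy measure} of $\Phi$, and denote its total mass by $\cA(\Phi)$. The density of $\mu$ is bounded. Moreover $\cA(\Phi)>0$. Otherwise $u$ would be constant on an open set, and a non-trivial combination of the $f_{i}$ would vanish there, contrary to unique continuation.

Let $\cF$ be the algebra of bounded locally Lipschitz functions $\phi$ on $M'$ with $\int|\nabla\phi|^{2}\,dw<\infty$. It contains the constants and the components $u_{i}$ of $u$. For $\phi,\psi\in\cF$ we set
\begin{equation*}
\cE(\phi,\psi):=\int\langle\nabla\phi,\nabla\psi\rangle\,dw,\qquad
Q(\phi,\psi):=\cE(\phi,\psi)-\int\phi\psi\,d\mu.
\end{equation*}
We write $\cE(\phi)$ and $Q(\phi)$ when $\psi=\phi$. For vector-valued or matrix-valued functions these forms are summed over the components.

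\begin{lem}\label{lem:transform}
For all $\phi\in\cF$ and all $i$ we have
\begin{equation}\label{eq:equation}
Q(u_{i},\phi)=0.
\end{equation}
Moreover, $Q$ is not negative definite on any two-dimensional subspace of $\cF$.
\end{lem}
\begin{proof}
Splitting the equation $\Delta(\rho u)=(V-\lambda_{1})\rho u$ into its parts parallel and orthogonal to $u$, we find on $M'$ that
\begin{equation*}
\Delta\rho=(V-\lambda_{1}+|\nabla u|^{2})\,\rho,\qquad \Div(\rho^{2}\nabla u)=-\rho^{2}|\nabla u|^{2}u.
\end{equation*}
If $\phi$ has compact support in $M'$, then integration by parts gives (\ref{eq:equation}) and $Q(\phi)=q(\rho\phi)$. Both assertions therefore hold for such functions.

Fix a smooth function $\beta:[0,\infty)\to[0,1]$ with $\beta=0$ on $[0,1]$ and $\beta=1$ on $[2,\infty)$, and put $\zeta_{s}:=\beta(\rho/s)$. Then
\begin{equation}\label{eq:zeta}
\cE(\zeta_{s})\leq C\int_{\{s<\rho<2s\}}|\nabla\rho|^{2}\,dv_{g}\to0\qquad(s\to0).
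\end{equation}
Hence for every $\phi\in\cF$ we have $\cE(\phi-\zeta_{s}\phi)\to0$ and $\zeta_{s}\phi\to\phi$ in $L_{2}(\mu)$. The lemma follows by approximation.
\end{proof}

The energy measure depends on the basis of $E$. We choose the basis by minimizing under a determinant constraint, as is customary for isotropic positions (cf. \cite{F}).

\begin{prop}\label{prop:isotropic}
If $m\geq3$, then $E$ has a basis $\Phi$ such that
\begin{equation}\label{eq:isotropic}
\mu(M)=1,\qquad\int u_{i}u_{j}\,d\mu=\frac{\delta_{ij}}{m}.
\end{equation}
\end{prop}
\begin{proof}
Let $\Phi$ be a $k$-tuple as above, and let $S$ be a symmetric $k\times k$ matrix. By (\ref{eq:angular}) and (\ref{eq:equation}),
\begin{equation*}
\cA(e^{tS}\Phi)=\int a(e^{tS}u)\,dw=Q(e^{tS}u)-Q(|e^{tS}u|)=-Q(|e^{tS}u|).
\end{equation*}
The expansion $|e^{tS}u|=1+t\langle Su,u\rangle+O(t^{2})$ holds in the $C^{1}$ norm of functions of $u\in\mathbb{S}^{k-1}$. Thus
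\begin{equation}\label{eq:variation}
\frac{d}{dt}\Big|_{t=0}\cA(e^{tS}\Phi)=2\int\langle Su,u\rangle\,d\mu.
\end{equation}

For $k=2$ we have $|\nabla u_{1}|^{2}=u_{2}^{2}|\nabla u|^{2}$, and hence $\int u_{1}^{2}\,d\mu=\cE(u_{1})=\int u_{2}^{2}\,d\mu$. In view of (\ref{eq:variation}), $\cA(e^{t}f_{1},e^{-t}f_{2})$ does not depend on $t$. By homogeneity,
\begin{equation}\label{eq:pair}
\cA(s_{1}f_{1},s_{2}f_{2})=s_{1}s_{2}\,\cA(f_{1},f_{2})\qquad(s_{1},s_{2}>0).
\end{equation}
Fatou's lemma shows that $\cA$ is lower semicontinuous. It therefore has a positive minimum $c_{0}$ on the compact set of $L_{2}(v_{g})$-orthonormal pairs in $E$.

Consider now the bases of $E$ with Gram determinant $1$ in $L_{2}(v_{g})$. After an orthogonal transformation, which does not change $\cA$, such a basis is $\Phi=(s_{1}e_{1},\dots,s_{m}e_{m})$, where the $e_{i}$ are orthonormal, $s_{1}\geq\dots\geq s_{m}>0$ and $\prod s_{i}=1$. If $F=(F',F'')$, then $|\nabla|F||^{2}\leq|\nabla|F'||^{2}+|\nabla F''|^{2}$, and so $a(F)\geq a(F')$ almost everywhere. Together with (\ref{eq:pair}) and $s_{1}s_{2}^{m-1}\geq1$, this gives
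\begin{equation*}
\cA(\Phi)\geq c_{0}\,s_{1}s_{2}\geq c_{0}\,s_{1}^{(m-2)/(m-1)}.
\end{equation*}
Hence $\cA$ attains its minimum among these bases. At a minimizer, (\ref{eq:variation}) vanishes whenever $\tr S=0$, so the matrix $(\int u_{i}u_{j}\,d\mu)$ is scalar. Multiplying $\Phi$ by a constant, we obtain (\ref{eq:isotropic}).
\end{proof}

\subsection{Key estimates}
We fix a basis satisfying (\ref{eq:isotropic}), and put
\begin{equation*}
\tQ(\phi,\psi):=Q(\phi,\psi)+\int\phi\,d\mu\int\psi\,d\mu.
\end{equation*}
The function $\phi_{0}:=\phi-\int\phi\,d\mu$ satisfies $Q(\phi_{0},1)=0$ and $Q(\phi_{0})=\tQ(\phi)$. Since $Q(1)=-1$, Lemma \ref{lem:transform} yields the Poincar\'e inequality
\begin{equation}\label{eq:Poincare}
0\leq\tQ(\phi)=\cE(\phi)-\int\phi_{0}^{2}\,d\mu\leq\cE(\phi).
\end{equation}
In particular, the Cauchy--Schwarz inequality holds for $\tQ$. We also obtain
\begin{equation}\label{eq:concentration}
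\mu\bigl(\{|\phi_{0}|>t\}\bigr)\leq\frac{\cE(\phi)}{t^{2}}\qquad(t>0).
\end{equation}
This is the first step of the Gromov--Milman concentration argument, and we will not need to iterate it.

By (\ref{eq:Poincare}), the first Dirichlet eigenvalue of an open set $\Omega$ with respect to $(\cE,\mu)$ is at least $1-\mu(\Omega)$. We compare this with the Rayleigh quotient of $|Pu|$, where $P$ is a projection of small rank.

\begin{prop}\label{prop:key}
Let $m\geq2^{16}$, and let $P$ be an orthogonal projection of $\mathbb{R}^{m}$ of rank $k\leq\sqrt{m}$. Then
\begin{equation*}
\int_{\{|Pu|\geq1/2\}}a(Pu)\,dw\leq\frac{C\,k}{m\log^{2}m}.
\end{equation*}
\end{prop}
\begin{proof}
Put $F:=Pu$ and $r:=|F|\leq 1$. From (\ref{eq:equation}) and (\ref{eq:isotropic}) we get
\begin{equation*}
\cE(r)\leq\cE(F)=\int r^{2}\,d\mu=\frac{k}{m}.
\end{equation*}
We use the layer function
\begin{equation}\label{eq:layer}
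\eta:=\Bigl(1+\frac{8\log r}{\log m}\Bigr)_{+},
\end{equation}
which vanishes on $\{r\leq m^{-1/8}\}$ and is at least $1/2$ on $\{r\geq1/2\}$. Since $Q(F,\eta^{2}F)=0$,
\begin{equation*}
Q(\eta F)=\int r^{2}|\nabla\eta|^{2}\,dw\leq\frac{64\,\cE(r)}{\log^{2}m}\leq\frac{64\,k}{m\log^{2}m}.
\end{equation*}
On the other hand, (\ref{eq:Poincare}) gives
\begin{equation*}
-Q(\eta r)\leq\Bigl(\int\eta r\,d\mu\Bigr)^{2}\leq\Bigl(m^{1/8}\,\frac{k}{m}\Bigr)^{2}\leq\frac{k}{m^{5/4}}.
\end{equation*}
By (\ref{eq:angular}) we have $Q(\eta F)-Q(\eta r)=\int\eta^{2}a(F)\,dw$. Adding the two estimates proves the proposition.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:surface}}
Let $M$ be a surface. We assume $m\geq3$, keep the basis of Proposition \ref{prop:isotropic}, and put
\begin{equation*}
N:=\max\{m,\,3-\chi(M)\}.
\end{equation*}
Let $D\geq2$ be a parameter. It will be chosen at the end of the proof, and until then the constants $C$ do not depend on it.

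We first cut $M$ into $O(N)$ pieces whose boundaries are short in the metric induced by $u$, once they are restricted to a subset of large measure. The use of a shortest-path tree and its dual comes from separator theorems for embedded graphs (\cite{LT}, \cite{GHT}, \cite{E}).

\begin{lem}\label{lem:decomposition}
There are disjoint open sets $U_{1},\dots,U_{J}$ with $J\leq32N$, which cover $M$ up to a null set, and a Lipschitz function $\theta:M\to[0,1]$ with $\supp\theta\subset M'$, such that:
\begin{enumerate}
\item $\mu(U_{j})\leq1/N$ for every $j$;
\item $\mu(\{\theta<1\})\leq CD^{-2}$, and $|\nabla\theta|\leq4D^{-1}|\nabla u|+\xi$ almost everywhere on $M'$, where $\xi\geq0$ and $\int\xi^{2}\,dw\leq(DN)^{-2}$;
\item for every $j$ and every $\epsilon\in(0,1)$ there is an orthogonal projection $P$ of rank at most $CD/\epsilon$ such that $|u-Pu|<\epsilon$ on $\partial U_{j}\cap\supp\theta$.
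\end{enumerate}
\end{lem}
\begin{proof}
Put $\xi:=4|\nabla\zeta_{s}|+4\sqrt{s}+|\nabla\zeta_{2s}|$. By (\ref{eq:zeta}) we can fix $s>0$ so that $\int\xi^{2}\,dw\leq(DN)^{-2}$ and $\mu(\{\zeta_{2s}<1\})\leq D^{-2}$. The map $\hat{u}:=\zeta_{s}u$ is smooth on $M$, and it is $1$-Lipschitz for the smooth metric $\omega^{2}g$, where $\omega^{2}:=|\nabla\hat{u}|^{2}+s$.

We identify $(M,\omega^{2}g)$ with a polyhedral surface by a $2$-bi-Lipschitz homeomorphism. Every closed polyhedral surface has a triangulation by acute Euclidean triangles (\cite{BZ}, \cite{Sa}). After repeated midpoint subdivision, all edges have length at most $1$ and all triangles have $\mu$-measure at most $1/N$.

Fix a vertex $o$. Let $\ell$ be the distance from $o$ in the $1$-skeleton, evaluated at the vertices and extended affinely to the triangles. Its slope along each edge is at most $1$. Every acute triangle has an angle in $[\pi/3,\pi/2)$, so $\ell$ is $2$-Lipschitz for the polyhedral metric. With respect to $g$ it follows that
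\begin{equation*}
|\nabla\ell|\leq4\omega\leq4|\nabla u|+\xi\quad\text{on }M',\qquad\cE(\ell)\leq25.
\end{equation*}
Let $\bar{\ell}:=\int\ell\,d\mu$ and
\begin{equation*}
\theta:=\zeta_{2s}\,\min\bigl\{1,\,(2-|\ell-\bar{\ell}|/D)_{+}\bigr\}.
\end{equation*}
Then (2) follows from (\ref{eq:concentration}). Note that $\hat{u}=u$ on $\supp\theta$.

Let $T$ be a shortest-path spanning tree of the $1$-skeleton, rooted at $o$. Join two triangles when they share an edge outside $T$. The resulting graph is connected, since the mod $2$ boundary of a non-empty proper set of triangles is a non-zero cycle and cannot lie in $T$. Let $T^{*}$ be a rooted spanning tree of this graph; its degrees are at most $3$. By Euler's formula, exactly $2-\chi(M)$ edges of the triangulation are used by neither $T$ nor $T^{*}$.

We mark some triangles. As long as the remaining part of $T^{*}$ has measure greater than $1/N$, mark a deepest vertex whose remaining subtree has measure greater than $1/N$, and set this subtree aside. This marks at most $N$ triangles. Next mark the root of $T^{*}$, and the two triangles at each of the $2-\chi(M)$ unused edges. Finally, close the marked set under taking lowest common ancestors in $T^{*}$, which at most doubles its size. We obtain a set $S$ with $|S|\leq8N$.

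The forest $T^{*}\setminus S$ has at most $3|S|$ components, each of measure at most $1/N$. A component is joined to $S$ by one edge of $T^{*}$ toward the root and by at most one other edge of $T^{*}$. Indeed, if two marked vertices had their parents in the component, then it would contain their lowest common ancestor. We take as pieces these components and the single triangles in $S$. Let $U_{j}$ be the interior of the union of the closed triangles in the $j$-th piece. Then $J\leq32N$, and (1) holds.

The boundary $\partial U_{j}$ is a mod $2$ cycle of the $1$-skeleton with at most three edges outside $T$. It is the sum of the fundamental cycles of these edges with respect to $T$. Hence it lies in the union of at most three edges and at most six paths of $T$ starting at $o$. On each of these paths $\ell$ is the arclength. Thus $\partial U_{j}\cap\supp\theta$ is covered by nine arcs of length at most $4D$. Their images under $\hat{u}$ have length at most $8D$, so they are covered by $CD/\epsilon$ open balls of radius $\epsilon$. The projection onto the span of the centers satisfies (3).
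\end{proof}

Let $P_{j}$ be the projection given by Lemma \ref{lem:decomposition} for $\epsilon=D^{-2}$. Its rank is at most $CD^{3}$. We put
\begin{equation*}
r_{j}:=|u-P_{j}u|.
\end{equation*}
The next lemma carries the smallness of $r_{j}$ from the boundary to the interior of $U_{j}$. A maximum principle does not suffice here, because the first Dirichlet eigenvalue of $U_{j}$ may be very close to $1$.

\begin{lem}\label{lem:interior}
If $m\geq D^{2}$, then
\begin{equation*}
\sum_{j}\int_{U_{j}}r_{j}\,d\mu\leq CD^{-1/2}.
\end{equation*}
\end{lem}
\begin{proof}
The function $h_{j}:=(r_{j}-D^{-2})_{+}1_{U_{j}}$ vanishes near $\partial U_{j}\cap\supp\theta$, so it is locally Lipschitz near $\supp\theta$. We claim that
\begin{equation}\label{eq:subsolution}
Q(h_{j},\psi)\leq D^{-2}\int_{U_{j}}\psi\,d\mu
\end{equation}
for all non-negative $\psi\in\cF$ supported in $\supp\theta$. Let $z:=u-P_{j}u$, and let $\kappa$ be a smooth non-decreasing function vanishing on $[0,D^{-2}]$. We test the equation $Q(z,\cdot)=0$ with $\psi\,\kappa(r_{j})\,(z/r_{j})\,1_{U_{j}}$. Dropping the non-negative terms $\psi\kappa'(r_{j})|\nabla r_{j}|^{2}$ and $\psi\kappa(r_{j})a(z)/r_{j}$, we get
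\begin{equation*}
\int_{U_{j}}\kappa(r_{j})\langle\nabla r_{j},\nabla\psi\rangle\,dw\leq\int_{U_{j}}\kappa(r_{j})\,r_{j}\,\psi\,d\mu.
\end{equation*}
Letting $\kappa$ increase to the indicator of $(D^{-2},\infty)$ proves (\ref{eq:subsolution}).

We define
\begin{equation*}
\theta_{1}:=(2\theta-1)_{+},\quad\phi_{j}:=\theta_{1}h_{j},\quad b_{j}:=\int\phi_{j}\,d\mu,\quad b:=\sum_{j}b_{j}.
\end{equation*}
The sum in the lemma is at most $b+D^{-2}+\mu(\{\theta<1\})$. It is therefore enough to prove $b\leq CD^{-1/2}$, and we may assume $b>0$. By (\ref{eq:subsolution}),
\begin{align*}
Q(\phi_{j})&=Q(h_{j},\theta_{1}^{2}h_{j})+\int h_{j}^{2}|\nabla\theta_{1}|^{2}\,dw\\
&\leq D^{-2}\mu(U_{j})+4\int_{U_{j}}|\nabla\theta|^{2}\,dw.
\end{align*}
Since $\cE(\theta)\leq CD^{-2}$ and $\sum_{j}\mu(U_{j})^{2}\leq1/N\leq D^{-2}$, we conclude that
\begin{equation}\label{eq:almost null}
\sum_{j}\tQ(\phi_{j})\leq CD^{-2}.
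\end{equation}

Let $R_{j}$ be the projection given by Lemma \ref{lem:decomposition} for $\epsilon=1/2$. Its rank is at most $CD$, and the function $y_{j}:=|R_{j}u|^{2}$ is greater than $3/4$ on $\partial U_{j}\cap\supp\theta$. We estimate $\sum_{j}Q(\phi_{j},y_{j})$ in two ways.

For the first estimate, consider the following elements of $\cF$:
\begin{equation*}
\psi_{j}:=(y_{j}-3/4)_{+},\qquad\tau_{j}:=\min\{2\theta,1\}\,(3/4-y_{j})_{+}1_{U_{j}}.
\end{equation*}
On the open set $\{\phi_{j}>0\}$ we have $y_{j}=3/4+\psi_{j}-\tau_{j}$, and so
\begin{equation*}
Q(\phi_{j},y_{j})=-\frac{3}{4}\,b_{j}+Q(\phi_{j},\psi_{j})-Q(\phi_{j},\tau_{j}).
\end{equation*}
Using (\ref{eq:subsolution}) and $|\nabla y_{j}|\leq2|\nabla u|$, we see that
\begin{align*}
Q(\phi_{j},\psi_{j})&=Q(h_{j},\theta_{1}\psi_{j})+\int_{U_{j}}\langle h_{j}\nabla\psi_{j}-\psi_{j}\nabla h_{j},\nabla\theta_{1}\rangle\,dw\\
&\leq D^{-2}\mu(U_{j})+6\int_{U_{j}}|\nabla u|\,|\nabla\theta|\,dw.
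\end{align*}
The sum of these terms is at most $C/D$. By (\ref{eq:Poincare}),
\begin{equation*}
|Q(\phi_{j},\tau_{j})|\leq\tQ(\phi_{j})^{1/2}\,\cE(\tau_{j})^{1/2}+\mu(U_{j})^{2}.
\end{equation*}
As the $U_{j}$ are disjoint, $\sum_{j}\cE(\tau_{j})\leq C$. Combining these bounds with (\ref{eq:almost null}), we obtain
\begin{equation}\label{eq:first}
\sum_{j}Q(\phi_{j},y_{j})\leq-\frac{3}{4}\,b+\frac{C}{D}.
\end{equation}

For the second estimate we use matrix-valued functions, with the Hilbert--Schmidt norm. Put
\begin{equation*}
R:=\frac{1}{b}\sum_{j}b_{j}R_{j},\qquad\Psi:=\sum_{j}\phi_{j}\,(R_{j}-R),\qquad Y:=u\otimes u,
\end{equation*}
and let $\phi:=\sum_{j}\phi_{j}$ and $y:=\langle Ru,u\rangle$. Then
\begin{equation}\label{eq:second}
\sum_{j}Q(\phi_{j},y_{j})=Q(\Psi,Y)+Q(\phi,y).
\end{equation}
We have $\int\Psi\,d\mu=0$ and $|R_{j}-R|^{2}\leq CD$. The disjointness of the $U_{j}$ and (\ref{eq:almost null}) give
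\begin{equation*}
\tQ(\Psi)=\sum_{j}|R_{j}-R|^{2}\,Q(\phi_{j})\leq CD\sum_{j}\tQ(\phi_{j})\leq\frac{C}{D}.
\end{equation*}
Since $\tQ(Y)\leq\cE(Y)=2$, it follows that $|Q(\Psi,Y)|=|\tQ(\Psi,Y)|\leq CD^{-1/2}$. Next, $0\leq R\leq I$ implies $|\nabla y|^{2}\leq4y\,|\nabla u|^{2}$. By (\ref{eq:isotropic}),
\begin{equation*}
\cE(y)\leq4\int y\,d\mu=\frac{4\tr R}{m}\leq\frac{C}{D}.
\end{equation*}
As $0\leq\phi\leq1$ and $\cE(\phi)\leq C$, we get $|Q(\phi,y)|\leq CD^{-1/2}$. Thus (\ref{eq:second}) is at least $-CD^{-1/2}$, and (\ref{eq:first}) yields $b\leq CD^{-1/2}$.
\end{proof}

It remains to pass from the values of $u$ to its gradient, and to apply Proposition \ref{prop:key} to each piece.

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Assume $m\geq\max\{D^{2},2^{16}\}$, and put $\epsilon:=D^{-4}m/N<1$. Let $P_{j}'$ be the projection onto the sum of the range of $P_{j}$ and the range of the projection given by Lemma \ref{lem:decomposition} for this $\epsilon$. Its rank is at most $k:=CD^{5}N/m$. The map $z_{j}:=u-P_{j}'u$ satisfies $|z_{j}|\leq r_{j}$ on $M'$, and $|z_{j}|<\epsilon$ on $\partial U_{j}\cap\supp\theta$.

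Let $\pi$ be the nearest point projection of $\mathbb{R}^{m}$ onto the closed ball of radius $\epsilon$ about the origin. Define $\hat{z}_{j}:=z_{j}$ on $U_{j}$, and $\hat{z}_{j}:=\pi(z_{j})$ elsewhere. This map is locally Lipschitz near $\supp\theta$. Since $\pi$ is monotone, $\langle\nabla z_{j},\nabla\hat{z}_{j}\rangle\geq0$ almost everywhere. We also set
\begin{equation*}
\eta_{j}:=\min\{1,(3-4r_{j})_{+}\},\qquad B_{j}:=\{r_{j}<3/4\}.
\end{equation*}
On $B_{j}$ we have $|P_{j}u|^{2}>7/16$, and so $\mu(B_{j})\leq CD^{3}/m$ by (\ref{eq:isotropic}). The equation $Q(z_{j},\theta\eta_{j}\hat{z}_{j})=0$ gives
\begin{align*}
\int_{U_{j}}\theta\eta_{j}|\nabla z_{j}|^{2}\,dw
&\leq\int_{B_{j}}|\hat{z}_{j}|\,|\nabla u|\,|\nabla(\theta\eta_{j})|\,dw+\int_{B_{j}}|\hat{z}_{j}|\,d\mu\\
&\leq9\int_{B_{j}}|\hat{z}_{j}|\,d\mu+\int|\nabla u|\,\xi\,dw\\
&\leq9\int_{U_{j}}r_{j}\,d\mu+9\,\epsilon\,\mu(B_{j})+\frac{1}{DN}.
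\end{align*}
The last two terms are at most $C/(DN)$. Let
\begin{equation*}
\Omega_{j}:=U_{j}\cap\{\theta=1\}\cap\{r_{j}\leq1/2\}.
\end{equation*}
Then $\theta\eta_{j}=1$ on $\Omega_{j}$, and Lemmas \ref{lem:decomposition} and \ref{lem:interior} imply
\begin{equation}\label{eq:restricted}
\sum_{j}\mu(\Omega_{j})\geq1-CD^{-1/2},\qquad\sum_{j}\int_{\Omega_{j}}|\nabla z_{j}|^{2}\,dw\leq CD^{-1/2}.
\end{equation}

Put $F_{j}:=P_{j}'u$. We have $|F_{j}|^{2}+|z_{j}|^{2}=1$ on $M'$, and $|z_{j}|\leq1/2\leq|F_{j}|$ on $\Omega_{j}$. Hence $|\nabla|F_{j}||\leq|\nabla z_{j}|$ on $\Omega_{j}$, and there
\begin{equation*}
a(F_{j})\geq|\nabla u|^{2}-2\,|\nabla z_{j}|^{2}.
\end{equation*}
By (\ref{eq:restricted}), we can now fix a universal constant $D$ for which
\begin{equation*}
\sum_{j}\int_{\Omega_{j}}a(F_{j})\,dw\geq\frac{1}{2}.
\end{equation*}
With this choice $k\leq CN/m$. If $k\leq\sqrt{m}$, then Proposition \ref{prop:key} gives
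\begin{equation*}
\frac{1}{2}\leq32N\,\frac{C\,k}{m\log^{2}m}\leq\frac{C\,N^{2}}{m^{2}\log^{2}m}.
\end{equation*}
If $k>\sqrt{m}$, then $m^{3/2}\leq CN$. In both cases $m\log m\leq CN$. When $m$ exceeds a universal constant, this forces $N>m$, and thus
\begin{equation*}
m\log m\leq C\,(3-\chi(M)).
\end{equation*}
The theorem follows.
\end{proof}

\begin{rem}\label{rem:comparison}
For an orientable surface of genus $\gamma\geq2$, the bounds of Besson \cite{B}, Nadirashvili \cite{N} and S\'evennec \cite{Se} are $4\gamma+3$, $4\gamma+1$ and $2\gamma+3$. The last one is the best earlier bound known to us that holds for all metrics. These results rest on the topology of nodal sets. Our constant is large, so Theorem \ref{thm:surface} improves on them only in large genus. Colin de Verdi\`ere's exact formula fails in genus $10$ and $17$ (\cite{FGPP}), which does not affect the question of the order of growth.

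The closest earlier result is the bound $O(\gamma/\log\log\gamma)$ of Letrouit and Machado \cite{LM} under pinched negative curvature, with a constant depending on the geometric bounds. Theorem \ref{thm:surface} is stronger also for hyperbolic surfaces, where examples of order $\sqrt{\gamma}$ are due to Colbois and Colin de Verdi\`ere \cite{CC}. The proofs in \cite{JTYZZ} and \cite{LM} use traces, and count nearby eigenvalues as well. For that count on graphs, the order $n/\log\log n$ is optimal (\cite{HSZZ}). Our argument applies only to exact multiplicities, because the change of basis in Proposition \ref{prop:isotropic} may be arbitrarily far from orthogonal.
\end{rem}

\subsection{Proof of Theorem \ref{thm:graph}}
On a graph the edges take the place of the sets $U_{j}$. Let $H$ be a Schr\"odinger operator on $G$. After adding a multiple of the identity, its second smallest eigenvalue is $0$. We put $E:=\ker H$ and $q(f,h):=\langle Hf,h\rangle$. By the Perron--Frobenius theorem, $H$ has exactly one negative eigenvalue, with a positive eigenvector $\varphi_{0}$.

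The following lemma replaces unique continuation. Its proof follows an argument of van der Holst \cite{H}.

\begin{lem}\label{lem:generic}
If $\dim E>d$, then there is a subspace $E'\subset E$ of codimension $d$ such that every non-zero $f\in E'$ satisfies $f(x)f(y)<0$ for some edge $xy$.
\end{l{em}}
\begin{proof}
Suppose that $f\in E\setminus\{0\}$ has no such edge. Let $X_{1},\dots,X_{l}$ be the components of the subgraph induced on $X:=\supp f$. Let $h_{i}$ be the multiple of $|f|1_{X_{i}}$ with $\langle h_{i},\varphi_{0}\rangle=1$. As $f$ has constant sign on $X_{i}$, we have $Hh_{i}=0$ on $X$. By the Perron--Frobenius theorem, $h_{i}$ is determined by $X_{i}$.

Since $q(h_{i},h_{j})=0$ for all $i,j$, and $q$ is non-negative on $\varphi_{0}^{\perp}$, we have $h_{i}-h_{j}\in E$. Thus $Hh_{i}$ does not depend on $i$. It is non-zero because $\langle Hh_{i},\varphi_{0}\rangle<0$. A vertex in its support lies outside $X$ and is adjacent to every $X_{i}$, so $l\leq d$. Hence all such $f$ lie in a finite union of subspaces of dimension at most $d$. A generic $E'$ meets each of them trivially.
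\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
In this proof we put $m:=\dim E-d$, and we may assume $m\geq2$. Take $E'$ as in Lemma \ref{lem:generic}. For a basis $\Phi=(f_{1},\dots,f_{m})$ of $E'$, let $\rho:=|\Phi|$ and $\cA(\Phi):=-q(\rho)$. As $q(f_{i})=0$, we have
\begin{align*}
\cA(\Phi)&=2\sum_{xy}|H_{xy}|\,\bigl(\rho(x)\rho(y)-\langle\Phi(x),\Phi(y)\rangle\bigr)\\
&\geq2\sum_{i}\sum_{xy}|H_{xy}|\,\bigl(|f_{i}(x)f_{i}(y)|-f_{i}(x)f_{i}(y)\bigr),
\end{align*}
where $xy$ runs over the edges. By Lemma \ref{lem:generic} and compactness, the last expression is at least $c_{0}\sum_{i}\Vert f_{i}\Vert^{2}$ with some $c_{0}>0$ independent of $\Phi$. Hence $\cA$ attains a positive minimum among the bases of Gram determinant $1$. We take a minimizer and rescale it so that $\cA(\Phi)=1$.

From now on all sums are restricted to the subgraph induced on $\{\rho>0\}$. We put $u:=\Phi/\rho$ and
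\begin{equation*}
c_{xy}:=|H_{xy}|\,\rho(x)\rho(y),\qquad\mu(x):=\sum_{y\sim x}c_{xy}\bigl(1-\langle u(x),u(y)\rangle\bigr).
\end{equation*}
The equation $H\Phi=0$ gives $\mu=-\rho\,H\rho$. Thus $\mu$ is a probability measure, and
\begin{equation*}
Q(\phi):=q(\rho\phi)=\sum_{xy}c_{xy}\bigl(\phi(x)-\phi(y)\bigr)^{2}-\int\phi^{2}\,d\mu.
\end{equation*}
The conclusions of Lemma \ref{lem:transform} are immediate for this form. Formula (\ref{eq:variation}) follows by differentiating $-q(\rho\,|e^{tS}u|)$. Hence (\ref{eq:isotropic}) and (\ref{eq:Poincare}) hold as before.

Fix an edge $x_{0}y_{0}$, and let $P$ be the projection onto the span of $u(x_{0})$ and $u(y_{0})$. Put $F:=Pu$ and $r:=|F|$, and define $\eta$ by (\ref{eq:layer}). We have
\begin{equation*}
\sum_{xy}c_{xy}\bigl(r(x)-r(y)\bigr)^{2}\leq\sum_{xy}c_{xy}|F(x)-F(y)|^{2}=\int r^{2}\,d\mu\leq\frac{2}{m}.
\end{equation*}
From $Q(F,\eta^{2}F)=0$ and the inequality $\sqrt{st}\,|\log s-\log t|\leq|s-t|$ we get
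\begin{equation*}
Q(\eta F)=\sum_{xy}c_{xy}\langle F(x),F(y)\rangle\bigl(\eta(x)-\eta(y)\bigr)^{2}\leq\frac{128}{m\log^{2}m}.
\end{equation*}
Moreover $-Q(\eta r)\leq(\int\eta r\,d\mu)^{2}\leq4m^{-7/4}$. All terms of the sum
\begin{equation*}
Q(\eta F)-Q(\eta r)=2\sum_{xy}c_{xy}\,\eta(x)\eta(y)\bigl(r(x)r(y)-\langle F(x),F(y)\rangle\bigr)
\end{equation*}
are non-negative, and at $x_{0}$ and $y_{0}$ we have $F=u$ and $r=\eta=1$. Therefore
\begin{equation*}
2\,c_{x_{0}y_{0}}\bigl(1-\langle u(x_{0}),u(y_{0})\rangle\bigr)\leq\frac{C}{m\log^{2}m}.
\end{equation*}
The sum of the left-hand side over all edges is the total mass of $\mu$, which is $1$. Hence $m\log^{2}m\leq Ce$, and (\ref{eq:graph}) follows. For the last assertion we take $H$ to be minus the adjacency matrix and use $n-1\leq e\leq dn/2$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:lines}}
We follow the reduction in \cite{JTYZZ}, with Theorem \ref{thm:graph} in place of their multiplicity bound.

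\begin{proof}[Proof of Corollary \ref{cor:lines}]
Consider $n\geq3$ equiangular lines in $\mathbb{R}^{k}$ with angle $\arccos\alpha$. The switching theorem of \cite{JTYZZ} provides a unit vector on each line such that the graph joining the pairs with inner product $-\alpha$ has maximum degree at most a constant $d_{\alpha}$ depending only on $\alpha$. Let $A$ be its adjacency matrix, and put $\lambda:=(1-\alpha)/(2\alpha)$. The Gram matrix of the vectors is $2\alpha(\lambda I-A)+\alpha\mathbf{1}\mathbf{1}^{T}$. Hence $\lambda I-A$ has rank at most $k+1$, and at most one negative eigenvalue.

By assumption no component of the graph has largest eigenvalue $\lambda$. Components with smaller largest eigenvalue do not contribute to the kernel of $\lambda I-A$. At most one component remains, and if $\lambda$ is one of its eigenvalues, then it is the second largest. Theorem \ref{thm:graph} now gives
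\begin{equation*}
n\leq k+1+C\,d_{\alpha}\,\frac{n}{\log^{2}n},
\end{equation*}
which implies the corollary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} G. Besson, \textit{Sur la multiplicit\'e de la premi\`ere valeur propre des surfaces riemanniennes}, Ann. Inst. Fourier 30 (1980), 109--128.

\bibitem{BZ} Yu. D. Burago and V. A. Zalgaller, \textit{Polyhedral embedding of a net}, Vestnik Leningrad. Univ. 15 (1960), 66--80.

\bibitem{Ch} S.-Y. Cheng, \textit{Eigenfunctions and nodal sets}, Comment. Math. Helv. 51 (1976), 43--55.

\bibitem{CLL} S. M. Cioab\u{a}, F. Lazebnik and W. Li, \textit{On the spectrum of Wenger graphs}, J. Combin. Theory Ser. B 107 (2014), 132--139.

\bibitem{CC} B. Colbois and Y. Colin de Verdi\`ere, \textit{Sur la multiplicit\'e de la premi\`ere valeur propre d'une surface de Riemann \`a courbure constante}, Comment. Math. Helv. 63 (1988), 194--208.

\bibitem{C1} Y. Colin de Verdi\`ere, \textit{Sur la multiplicit\'e de la premi\`ere valeur propre non nulle du laplacien}, Comment. Math. Helv. 61 (1986), 254--270.

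\bibitem{C2} Y. Colin de Verdi\`ere, \textit{Construction de laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. (4) 20 (1987), 599--615.

\bibitem{E} D. Eppstein, \textit{Dynamic generators of topologically embedded graphs}, Proc. 14th ACM-SIAM Symposium on Discrete Algorithms (2003), 599--608.

\bibitem{F} J. Forster, \textit{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. 65 (2002), 612--625.

\bibitem{FGPP} M. Fortier Bourque, \'E. Gruda-Mediavilla, B. Petri and M. Pineault, \textit{Two counterexamples to a conjecture of Colin de Verdi\`ere on multiplicity}, arXiv:2312.03504.

\bibitem{FS} K. Funano and Y. Sakurai, \textit{Concentration of eigenfunctions of the Laplacian on a closed Riemannian manifold}, Proc. Amer. Math. Soc. 147 (2019), 3155--3164.

\bibitem{GHT} J. R. Gilbert, J. P. Hutchinson and R. E. Tarjan, \textit{A separator theorem for graphs of bounded genus}, J. Algorithms 5 (1984), 391--407.

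\bibitem{GM} M. Gromov and V. D. Milman, \textit{A topological application of the isoperimetric inequality}, Amer. J. Math. 105 (1983), 843--854.

\bibitem{HSZZ} M. Haiman, C. Schildkraut, S. Zhang and Y. Zhao, \textit{Graphs with high second eigenvalue multiplicity}, Bull. Lond. Math. Soc. 54 (2022), 1630--1652.

\bibitem{H} H. van der Holst, \textit{A short proof of the planarity characterization of Colin de Verdi\`ere}, J. Combin. Theory Ser. B 65 (1995), 269--272.

\bibitem{JTYZZ} Z. Jiang, J. Tidor, Y. Yao, S. Zhang and Y. Zhao, \textit{Equiangular lines with a fixed angle}, Ann. of Math. (2) 194 (2021), 729--743.

\bibitem{LM} C. Letrouit and S. Machado, \textit{Maximal multiplicity of Laplacian eigenvalues in negatively curved surfaces}, Geom. Funct. Anal. 34 (2024).

\bibitem{LT} R. J. Lipton and R. E. Tarjan, \textit{A separator theorem for planar graphs}, SIAM J. Appl. Math. 36 (1979), 177--189.

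\bibitem{MRS} T. McKenzie, P. M. R. Rasmussen and N. Srivastava, \textit{Support of closed walks and second eigenvalue multiplicity of graphs}, Proc. 53rd ACM Symposium on Theory of Computing (2021), 396--407.

\bibitem{N} N. S. Nadirashvili, \textit{Multiple eigenvalues of the Laplace operator}, Math. USSR-Sb. 61 (1988), 225--238.

\bibitem{Sa} S. Saraf, \textit{Acute and nonobtuse triangulations of polyhedral surfaces}, European J. Combin. 30 (2009), 833--840.

\bibitem{Se} B. S\'evennec, \textit{Multiplicity of the second Schr\"odinger eigenvalue on closed surfaces}, Math. Ann. 324 (2002), 195--211.

\end{thebibliography}

\end{document}
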